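\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ov}{\overline}

\title{Accessibility and JSJ-decompositions of\\ finitely generated linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wall's accessibility conjecture for finitely generated linear groups in every characteristic and, more generally, bound the size of their splittings over subgroups that contain no non-abelian free group. We deduce that a finitely generated linear group has a JSJ-decomposition over any family of such subgroups.
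\end{abstract}

\section{Introduction}

By Stallings' theorem \cite{St71}, a finitely generated group with more than one end splits over a finite subgroup. Wall \cite{Wall} conjectured that repeated splitting always stops, that is, that every finitely generated group is \emph{accessible}. Linnell \cite{Lin} confirmed this when the finite subgroups have bounded order, and Dunwoody \cite{D85} when the group is finitely presented. The conjecture is false in general \cite{D93}, and Wilkes \cite{Wil} showed that it fails even for residually $p$-finite groups.

This leaves the case of linear groups. In characteristic zero Linnell's theorem applies, by Selberg's lemma. In characteristic $p$ a finitely generated linear group may have no finite presentation and arbitrarily large finite subgroups, as $C_p\wr\Z\leq\GL_2(\F_p(t))$ does. As far as we know, Wall's conjecture has remained open for this class.

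The same question makes sense for infinite edge groups. Call a group \emph{small} if it contains no non-abelian free group. Bestvina and Feighn \cite{BF1} bounded the number of edges in a reduced splitting of a finitely presented group over small subgroups, and showed that finite generation is not enough \cite{BF2}. For finitely generated groups there are bounds under acylindricity assumptions on the splitting, due to Sela \cite{Sela}, Weidmann \cite{W02,W12} and Hill \cite{Hill}. Our main result is that linear groups need neither a finite presentation nor acylindricity (cf.\ Theorem \ref{bound}).

\begin{thm}\label{main}
Let $R$ be a commutative ring and $G$ a finitely generated subgroup of $\GL_n(R)$. There is a constant $c$ such that every minimal reduced graph of groups with small edge groups and fundamental group $G$ has at most $c\cdot d(G)$ edges. The constant depends only on $n$ if $R$ is a field of characteristic zero, or if $R$ is any field and the edge groups are soluble.
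\end{thm}

\begin{cor}\label{wall}
Every finitely generated linear group is accessible: it is the fundamental group of a finite graph of groups with finite edge groups whose vertex groups have at most one end.
\end{cor}

We apply the bound to JSJ-decompositions. For finitely presented groups these were constructed by Rips--Sela \cite{RS}, Dunwoody--Sageev \cite{DS} and Fujiwara--Papasoglu \cite{FP}, and over an arbitrary family of edge groups by Guirardel--Levitt \cite{GL}. For finitely generated groups they need not exist, and the existence theorems of \cite{Sela,GL} rely on acylindricity. We use the definition of \cite{GL}, recalled in Subsection \ref{trees}, and prove the following (cf.\ Theorem \ref{jsj}).

\begin{thm}\label{mainjsj}
Let $G$ be a finitely generated linear group and $\A$ a family of small subgroups, closed under conjugation and under taking subgroups. Then $G$ has a JSJ-decomposition over $\A$.
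\end{thm}

For instance, $\A$ may consist of the cyclic, abelian, virtually polycyclic or amenable subgroups of $G$.

The plan of the proof is the one that Castellano and Zalesskii \cite{CZ} proposed for acylindrical splittings of pro-$p$ groups. One counts generators to single out boundedly many vertices, among them the pending ones. One then shows that the lines between these vertices generate subgroups too special to carry a long reduced splitting. Finally one starts from a splitting of maximal size to obtain a JSJ-decomposition. In \cite{CZ} the count takes place in the Frattini quotient and a long line generates a free product. Here we count with the dimensions of the linear spans of the vertex and edge groups. Along the remaining lines the span is constant, so each line generates a group satisfying a law. No statement of \cite{CZ} is used.

Several of our tools adapt known ones. Proposition \ref{count} has the shape of Linnell's inequality, and Proposition \ref{acyl} is a variant of acylindrical accessibility. Both are proved with Stallings folds \cite{St83}, as in \cite{D98,W12}, and families of subgroups of finite height appear in this context in \cite{Hill}. Proposition \ref{limit} combines Dunwoody's tracks \cite{D85} with an argument modelled on Scott's lemma \cite{Sco} and its extension by Guirardel \cite{Gui}.

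\medskip
Section 2 fixes the terminology and introduces dimension functions, which carry all the information about linear groups that we need. Section 3 contains the proof of Theorem \ref{main}. In Section 4 we study infinite sequences of refinements and prove Corollary \ref{wall} and Theorem \ref{mainjsj}. Note that the latter is an existence theorem: we do not describe the flexible vertex groups. Section 5 explains the following example, which shows that the constant in Theorem \ref{main} has to depend on $n$.

\begin{example}
The group $\langle a_0,\dots,a_k\mid a_i^2=a_{i+1}^3,\ 0\leq i<k\rangle$ is $2$-generated and linear over $\Z$, and it has a reduced splitting over cyclic subgroups with $k$ edges.
\end{example}

\section{Notation, definitions and basic results}

\begin{para}{\bf Notation.}
We write $d(G)$ for the least number of generators of $G$ and $G_x$ for the stabilizer of $x$. If $\sigma$ is a segment of a tree, $G_\sigma$ is its pointwise stabilizer. A group is \emph{linear} if it embeds in $\GL_n(R)$ for some $n$ and some commutative ring $R$.
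\end{para}

\begin{para}{\bf Conventions.}
Groups act on graphs without inversions. A \emph{$G$-graph} is a connected graph on which $G$ acts with finitely many orbits of edges. A \emph{morphism} is an equivariant map of graphs that sends vertices to vertices and each edge to an edge or to a vertex. We identify a $G$-tree $T$ with the graph of groups over $G\backslash T$, see \cite{Serre}.
\end{para}

\subsection{Groups acting on trees}\label{trees}

A subgroup is \emph{elliptic} in a $G$-tree if it fixes a vertex or, equivalently, has bounded orbits. The tree is \emph{trivial} if $G$ is elliptic, and \emph{minimal} if it has no proper invariant subtree. If $G$ is finitely generated and $T$ is minimal, then $\Gamma=G\backslash T$ is finite and its first Betti number is at most $d(G)$. A vertex of $\Gamma$ of valency one is \emph{pending}; by minimality its group is strictly larger than the incident edge group.

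\begin{defn}
A vertex of $\Gamma$ is \emph{inessential} if it has valency two, is not the vertex of a loop, and its group equals one of the two incident edge groups. Otherwise it is \emph{essential}. As in \cite{BF1}, the graph of groups is \emph{reduced} if all its vertices are essential.
\end{defn}

A tree $T$ \emph{refines} $T'$ if $T'$ is obtained from $T$ by collapsing some orbits of edges. It \emph{dominates} $T'$ if its vertex stabilizers are elliptic in $T'$. An \emph{$\A$-tree} is a $G$-tree with edge stabilizers in $\A$, and a subgroup is \emph{universally elliptic} if it is elliptic in every $\A$-tree. A \emph{JSJ-decomposition over $\A$} is an $\A$-tree with universally elliptic edge stabilizers that dominates every other such tree.

We shall use the following standard facts. See \cite{PV} for the first and \cite[Sections 1 and 2]{GL} for the others.
\begin{enumerate}
\item[(F1)] A small group acting on a tree fixes a vertex, fixes an end or preserves a line.
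\item[(F2)] If a vertex stabilizer of $T$ acts on a tree $S$ in which the incident edge stabilizers are elliptic, then $T$ can be refined by replacing that vertex with $S$.
\item[(F3)] If the edge stabilizers of $T$ are elliptic in $T'$, then $T$ has a refinement dominating $T'$ each of whose edge stabilizers fixes an edge of $T$ or of $T'$.
\item[(F4)] If $G$ is finitely generated and $T$ is minimal, each vertex group of $G\backslash T$ is generated by the incident edge groups and finitely many elements.
\end{enumerate}

Let $e,e'$ be edges of a $G$-graph that lie in different orbits, have the same stabilizer and go from a vertex $z$ to vertices $z',z''$. To \emph{slide} $e'$ along $e$ is to move the initial vertex of $e'$ to $z'$, equivariantly. This changes neither the stabilizers nor the homotopy type of the graph. Sliding $e'$ and then collapsing its orbit is the same as folding $e$ with $e'$.

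\subsection{Dimension functions}

\begin{defn}
A \emph{dimension function of height $h$} on $G$ is a conjugation invariant function $r$ from the subgroups of $G$ to $\{0,\dots,h\}$ such that
\begin{enumerate}
\item[(i)] $H\leq K$ implies $r(H)\leq r(K)$;
\item[(ii)] among the subgroups $K\geq H$ with $r(K)=r(H)$ there is a largest one, the \emph{closure} $\ov H$;
\item[(iii)] $H\leq K$ implies $\ov H\leq\ov K$.
\end{enumerate}
We call $r(H)$ the \emph{dimension} of $H$. We say that $H$ is \emph{closed} if $H=\ov H$, and \emph{tame} if $\ov H$ is small.
\end{defn}

Nested subgroups of the same dimension have the same closure, so they are equal if the smaller one is closed. A dimension function restricts to any subgroup $B$, where the closure of $H$ becomes $B\cap\ov H$.

\begin{lem}\label{closedvertex}
Let $v$ be a vertex of a $G$-tree with at least three incident edges. If $G_v$ is tame and permutes these edges transitively, then $G_v$ is closed.
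\end{lem}

\begin{proof}
The group $G_v$ fixes no edge, so it fixes no other vertex and no end. A line preserved by $G_v$ would pass through $v$ and give an invariant pair of edges at $v$, which is impossible. By (F1) the group $\ov{G_v}$ fixes a vertex, and this vertex must be $v$.
\end{proof}

\begin{prop}\label{linear}
A finitely generated subgroup $G$ of $\GL_n(R)$ has a dimension function for which all small subgroups are tame. If $R$ is a field of characteristic zero, the height can be bounded in terms of $n$. The same holds over any field if only the soluble subgroups are required to be tame.
\end{prop}

\begin{proof}
Unless $R$ is a field, replace it by a finitely generated subring, and then embed this in an Artinian ring by means of a primary decomposition of zero. So we may assume that $R$ is Artinian.

We first find $k$ and $e$ such that all small subgroups satisfy the law $\omega=\delta_k(x_1^e,\dots,x_{2^k}^e)$, where $\delta_k$ is the law defining soluble groups of derived length at most $k$. It suffices to consider finitely generated small subgroups $H$. Suppose that $R$ is a field. Then $H$ is virtually soluble \cite{Tits}. We use the following classical results, all of which are in \cite{Weh}.
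\begin{itemize}
\item Soluble subgroups of $\GL_n(R)$ have derived length at most some $k=k(n)$.
\item $G$ has a normal subgroup $G_0$ of finite index that is residually $p$-finite for some prime $p$.
\item A linear algebraic group over an algebraically closed field is the product of its identity component and a finite subgroup.
\item In characteristic zero a finite subgroup of $\GL_n$ has an abelian subgroup of index at most some $j(n)$.
\end{itemize}
Since $H\cap G_0$ is virtually soluble, its finite $p$-quotients have bounded derived length. Hence it is soluble, and we can take $e=[G:G_0]$. In characteristic zero the last two results, applied to the Zariski closure of $H$, allow us to take $e=j(n)!$. For soluble subgroups $e=1$ will do. For a general Artinian ring with radical $J$, the ring $R/J$ is a finite product of fields and the kernel of $\GL_n(R)\to\GL_n(R/J)$ is nilpotent, so we only have to increase $k$ and $e$.

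Let $\ell$ be the length of $\omega$, let $V=R^n$, and let $\rho$ be the representation of $G$ on $(R\oplus V\oplus V^*)^{\otimes\ell}$. Define $r(H)$ to be the length of the $R$-module $R\rho(H)$ spanned by $\rho(H)$. This module is an algebra, so by the Cayley--Hamilton theorem
$$\ov H=\{g\in G\mid\rho(g)\in R\rho(H)\}$$
is a subgroup. Thus $r$ is a dimension function, of height $(2n+1)^{2\ell}$ times the length of $R$.

Fix the values of all variables of $\omega$ except one, say $g$. The entries of the matrix $\omega-1$ are polynomials of degree at most $\ell$ in the entries of $g$ and $g^{-1}$, and hence are linear functions of $\rho(g)$. If they vanish on $H$, they vanish on $\ov H$. Treating the variables one at a time, we see that $\ov H$ satisfies $\omega$ whenever $H$ does. A group satisfying $\omega$ is small.
\end{proof}

\section{Accessibility}

In this section $G$ is a group with a dimension function $r$ of height $h$. For a subgroup $H$ and a $G$-graph $X$ put
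$$w(H)=3^{-r(H)},\qquad \chi(X)=\sum_{e\in G\backslash E(X)}w(G_e)-\sum_{v\in G\backslash V(X)}w(G_v).$$
Subdivisions and slides do not change $\chi$.

\begin{lem}\label{collapse}
Let $X'$ be obtained from a $G$-graph $X$ by collapsing the orbit of an edge $e$. Then $\chi(X')\leq\chi(X)$. If equality holds, then the vertices of $e$ lie in different orbits and one of them has a stabilizer of dimension $r(G_e)$.
\end{lem}

\begin{proof}
Let $u,v$ be the vertices of $e$ and let $K$ be the stabilizer of their image in $X'$. If $v\in Gu$, then
$$\chi(X')-\chi(X)=w(G_u)-w(G_e)-w(K)<0.$$
Otherwise $K=\langle G_u,G_v\rangle$ and
$$\chi(X')-\chi(X)=w(G_u)+w(G_v)-w(G_e)-w(K).$$
This is negative if $r(G_u)$ and $r(G_v)$ both exceed $r(G_e)$. If, say, $r(G_u)=r(G_e)$, then $G_u\leq\ov{G_e}\leq\ov{G_v}$. So $r(K)=r(G_v)$ and the difference is zero.
\end{proof}

Collapsing all edges shows that $\chi(X)\geq-1$. For the rest of the section $G$ is finitely generated and $d=d(G)\geq1$.

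\begin{prop}\label{count}
Every minimal $G$-tree $T$ satisfies $\chi(T)\leq d-1$.
\end{prop}

\begin{proof}
Consider the $G$-graphs $X$ with $\chi(X)\leq d-1$ that have a morphism $\phi\colon X\to T$. A subdivided Cayley graph is one of them. Choose $X$ with the fewest orbits of edges and, subject to this, with $\sum_{e\in G\backslash E(X)}r(G_e)$ maximal. Identify each vertex or edge $x$ with $gx$ for all $g\in G_{\phi(x)}\cap\ov{G_x}$. This respects incidence and changes neither the quotient graph nor the dimensions of the stabilizers. So we may assume that $G_x=G_{\phi(x)}\cap\ov{G_x}$ for all $x$. By Lemma \ref{collapse}, $\phi$ sends no edge to a vertex.

Let $e$ be an edge from $u$ to $v$ and put $H=G_u\cap G_{\phi(e)}$. We claim that $H=G_e$. If not, then $r(H)>r(G_e)$. Equivariantly, add a vertex $u'$ and an edge from $u$ to $u'$, both with stabilizer $H$, and move the initial vertex of $e$ to $u'$. This does not change $\chi$. Send $u'$ to $\phi(v)$ and collapse the orbit of $e$. The resulting graph contradicts the choice of $X$.

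Now let $e,e'$ be edges at $u$ with the same image. By the claim $G_e=G_{e'}$. If they lay in different orbits, a slide and a collapse would reduce the number of orbits of edges. So $e'=ge$ for some $g$. Then $g$ fixes $\phi(e)$ and its vertices, so $gu=u$. By the claim $g\in G_e$, that is, $e'=e$.

Thus $\phi$ is locally injective. As $X$ is connected and $T$ is a minimal tree, $\phi$ is an isomorphism.
\end{proof}

Adding a pending vertex whose group has the same dimension as its edge group does not change $\chi$. To count such vertices we need a form of acylindrical accessibility in which the stabilizers of long segments have low dimension but need not be trivial.

\begin{prop}\label{acyl}
Let $T$ be a minimal $G$-tree and let $k\geq1$ and $m\geq0$. Suppose that
\begin{enumerate}
\item[(a)] $r(G_e)\geq m$ for every edge $e$;
\item[(b)] $r(G_\sigma)<m$ for every segment $\sigma$ of length greater than $k$;
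\item[(c)] for every segment $\sigma$, the group $\ov{G_\sigma}$ fixes all edges of $\sigma$ except possibly the first and the last.
\end{enumerate}
Then $T$ has at most $6^mkd$ orbits of edges.
\end{prop}

\begin{proof}
We may assume that $T$ has an edge. For $K\leq G$, a \emph{$(K,\mu)$-frame} is a non-empty connected $K$-invariant graph whose vertices are vertices of $T$ and whose edges are oriented segments $\sigma$ of $T$, joining their endpoints, with $r(G_\sigma)\geq\mu$. Its \emph{size} is the number of $K$-orbits of edges. The union of its vertices and segments is a $K$-invariant subtree, which we call its \emph{support}.

A generating set gives a $(G,0)$-frame of size at most $d$. We shall show that, for $\mu<m$, a $(G,\mu)$-frame of size $N$ yields a $(G,\mu+1)$-frame of size at most $6N$. This suffices, because a $(G,m)$-frame has support $T$ and its segments have length at most $k$.

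\smallskip
Consider a $G$-graph $Z$ whose edge stabilizers are closed of dimension $\mu$, together with an equivariant choice of a $(G_z,\mu+1)$-frame $\Phi_z$ for each vertex $z$. Let $T_z$ consist of the support of $\Phi_z$ and all vertices $t$ of $T$ with $r(G_z\cap G_t)>\mu$. The group $G_z\cap G_t$ fixes the segment from $t$ to the support. Hence $T_z$ spans a subtree with no further vertices, which we also denote by $T_z$, and
\begin{itemize}
\item[$(*)$] each vertex of $T_z$ is joined to a vertex of $\Phi_z$ by a chain of at most two segments whose stabilizers have dimension greater than $\mu$.
\end{itemize}
We call $Z$ a \emph{system} if $T_z$ and $T_{z'}$ are at distance at most $1$ whenever $z$ and $z'$ are adjacent. A vertex $z$ is \emph{thin} if $r(G_z)=\mu$ and $\Phi_z$ is a single vertex. In that case $T_z=\Phi_z$, and $G_z=G_e$ for every edge $e$ at $z$. If $Z$ has $a$ orbits of edges and $b$ orbits of thin vertices, its \emph{cost} is
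$$4(a-b)+\sum_{z\in G\backslash V(Z)}\mathrm{size}(\Phi_z).$$

There is a system of cost at most $6N$. Indeed, in the given frame cut the first and last edge off each segment whose stabilizer has dimension $\mu$, keeping all the pieces. By (a) and (c), at most $N$ orbits of segments now have a stabilizer of dimension $\mu$, and these stabilizers are closed. Subdivide these segments into edges of length one by new thin vertices. Collapse each component of the subgraph formed by the old vertices and the other segments to a vertex $z$, and take that component as $\Phi_z$. Each of the $N$ original orbits contributes at most $2+4$ to the cost.

Choose a system $Z$ of cost at most $6N$ with the fewest orbits of edges.

\smallskip\noindent\emph{Claim 1. If an edge $e$ joins $z$ to $z'$, then $T_z\cap T_{z'}=\emptyset$.}

Suppose that $t\in T_z\cap T_{z'}$. Collapse the orbit of $e$, and let $y$ be the image of $e$. Up to symmetry there are three cases.
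\begin{itemize}
\item If $z$ is thin and $z'\notin Gz$, then $G_y=G_{z'}$. Put $\Phi_y=\Phi_{z'}$.
\item If $z$ is thin and $z'=gz$, then $G_y=\langle G_z,g\rangle$ fixes $t$. Put $\Phi_y=\{t\}$.
\item If neither vertex is thin, join $t$ to $\Phi_z$ and to $\Phi_{z'}$ by at most four segments as in $(*)$. Let $\Phi_y$ be the union of the $G_y$-translates of $\Phi_z$, $\Phi_{z'}$ and these segments. It is connected, because the subgraph collapsed to $y$ is connected and $G_y$ is transitive on its edges.
\end{itemize}
In each case $T_y\supseteq T_z\cup T_{z'}$, so we obtain a system with one orbit of edges fewer. In the first two cases at most one orbit of thin vertices is lost and the sum of the sizes does not grow. In the third case no thin vertex is lost and the sum grows by at most $4$. So the cost does not grow, a contradiction.

\smallskip
By Claim 1, each edge $e$ from $z$ to $z'$ determines an edge $\hat e$ of $T$ joining $T_z$ to $T_{z'}$, and $G_e$ fixes $\hat e$.

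\smallskip\noindent\emph{Claim 2. If $e,f$ are edges at $z$ with $\hat e=\hat f$, then $e=f$.}

Let $t$ be the vertex of $\hat e$ outside $T_z$. Then $r(G_z\cap G_t)\leq\mu$. This group contains the closed subgroups $G_e$ and $G_f$ of dimension $\mu$, so all three coincide. If $e$ and $f$ lay in different orbits, a slide would give a system with the same cost and the same number of orbits that violates Claim 1. So $f=ge$ for some $g$. Then $g$ fixes both vertices of $\hat e$, so $gz=z$ by Claim 1. Hence $g\in G_z\cap G_t=G_e$.

\smallskip
Now join the disjoint union of the trees $T_z$ by one copy of $\hat e$ for each edge $e$ of $Z$. The resulting connected graph maps to $T$ locally injectively, by Claim 2, and therefore injectively. Thus $G_e=G_{\hat e}$ for every edge $e$ of $Z$. Since $\mu<m$, condition (a) shows that $Z$ has no edges. Its only vertex $z$ has stabilizer $G$ and is not thin. So $\Phi_z$ is a $(G,\mu+1)$-frame of size at most $6N$.
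\end{proof}

Call a vertex of a graph of groups \emph{flat} if it has valency one or two and its group has the same dimension as each incident edge group. In the next two lemmas $T$ is a minimal $G$-tree with tame edge stabilizers, and $\Gamma=G\backslash T$.

\begin{lem}\label{pending}
At most $d$ pending vertices of $\Gamma$ have a group in which the edge group has index $2$. For each $m$, at most $2\cdot6^md$ of the other flat pending vertices have a group of dimension $m$.
\end{lem}

\begin{proof}
If there are $l$ vertices of the first kind, then $G$ maps onto $(\Z/2)^l$, so $l\leq d$.

Let $W$ be the set of vertices of $T$ that lie over vertices of the second kind. For $v\in W$ the group $G_v$ is tame, hence closed by Lemma \ref{closedvertex}, and it fixes no other vertex. So $r(G_u\cap G_v)<m$ for distinct $u,v\in W$. In particular, no two vertices of $W$ are adjacent.

Collapse all edges that have no vertex in $W$. The new tree is minimal, and its edge stabilizers have dimension $m$. The first and the last edge of any segment $\sigma$ each contain a vertex of $W$. Both of these vertices are fixed by $\ov{G_\sigma}$, and they are distinct if $\sigma$ has length at least $3$. So Proposition \ref{acyl} applies with $k=2$.
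\end{proof}

\begin{lem}\label{line}
An embedded path in $\Gamma$ all of whose vertices are flat of valency two contains at most two essential vertices.
\end{lem}

\begin{proof}
Lift the path to a segment of $T$. All stabilizers along this segment have the same closure $H$, which is small. Suppose that $u,v,v'$ are vertices of the segment, in this order, lying over essential vertices. Their stabilizers fix no edge. So $H$ fixes no vertex and no end, and by (F1) it preserves a line. This line passes through $u$, $v$ and $v'$. Hence $G_v$ preserves the pair of edges of the segment at $v$. These edges lie in different orbits, so $G_v$ fixes them, a contradiction.
\end{proof}

\begin{thm}\label{bound}
Let $G$ be a non-trivial finitely generated group with a dimension function of height $h$, and let $T$ be a minimal $G$-tree with tame edge stabilizers. Then $\Gamma=G\backslash T$ has at most $32\cdot6^hd(G)$ essential vertices. If $\Gamma$ is reduced, it has at most $6^{h+2}d(G)$ edges.
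\end{thm}

\begin{proof}
We may assume that $\Gamma$ has an edge. Write $\chi(T)=\sum_{v\in V(\Gamma)}\chi_v$, where
$$\chi_v=\tfrac12\sum_{e\text{ at }v}w(G_e)-w(G_v)$$
and loops are counted twice. If $v$ is flat of valency two, then $\chi_v=0$. If $v$ is flat and pending, then $\chi_v=-w(G_v)/2$. If $v$ is not flat, then $\chi_v\geq w(G_v)/2\geq3^{-h}/2$.

By Lemma \ref{pending} there are at most $4\cdot6^hd$ flat pending vertices, and their weights $w(G_v)$ add up to at most
$$d+\sum_{m=0}^h2\cdot2^md\leq2^{h+2}d.$$
Proposition \ref{count} now shows that at most $3^h(2+2^{h+2})d\leq6\cdot6^hd$ vertices are not flat. So all but at most $N=10\cdot6^hd$ vertices are flat of valency two.

The flat vertices of valency two lie on at most $N+d$ paths as in Lemma \ref{line}. Hence there are at most $N+2(N+d)\leq32\cdot6^hd$ essential vertices. The last assertion follows from $|E(\Gamma)|<|V(\Gamma)|+d$.
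\end{proof}

Theorem \ref{main} follows from Theorem \ref{bound} and Proposition \ref{linear}.

\section{Decomposing linear groups}

\subsection{Unfoldings}

Let $G$ be a finitely generated group with a dimension function. Let $T_0,T_1,\dots$ be minimal $G$-trees with tame edge stabilizers, each refining the previous one. We regard an orbit of edges of $T_n$ as an orbit of edges of all later trees. For a finite set $I$ of such orbits, let $T_I$ be the tree obtained from $T_n$, with $n$ large, by collapsing all other orbits. Distances in $T_n$ are the sums of the distances in its one-orbit collapses. So a subgroup that is elliptic in all of these collapses is elliptic in $T_n$.

Let $f$ be an end of an edge of $G\backslash T_I$, with edge group $C$ and vertex group $B$. We say that an orbit $\varepsilon\notin I$ \emph{unfolds} $f$ if $T_{I\cup\{\varepsilon\}}$ is obtained by splitting $B$ as a non-trivial amalgam $C*_{C'}B'$, with $f$ attached to the factor $C$.

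\begin{lem}\label{unfold}
There is a finite set $I$, containing the orbits of $T_0$, with the following properties.
\begin{enumerate}
\item[(i)] For every $\varepsilon\notin I$, either $T_I$ dominates $T_{I\cup\{\varepsilon\}}$, or $\varepsilon$ unfolds an end of an edge of $G\backslash T_I$.
\item[(ii)] The orbits unfolding a given end $f$ are linearly ordered in such a way that $\varepsilon_1<\dots<\varepsilon_n$ split $B$ as a line of groups
\begin{equation}\label{eq:line}
B=C_0*_{C_1}C_1*_{C_2}\cdots*_{C_{n-1}}C_{n-1}*_{C_n}B_n,\qquad C_0=C.
\end{equation}
In particular, $T_{I\cup\{\varepsilon'\}}$ dominates $T_{I\cup\{\varepsilon\}}$ if $\varepsilon<\varepsilon'$, and each dominates the other if the two edge groups are equal.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I_0$ be the set of orbits of $T_0$. Call a finite set $I\supseteq I_0$ good if every inessential vertex of $G\backslash T_I$ is incident to an edge of $I_0$. The set $I_0$ is good, and by Theorem \ref{bound} good sets have bounded size. Let $I$ be a maximal one.

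If $\varepsilon\notin I$, then $G\backslash T_{I\cup\{\varepsilon\}}$ has an inessential vertex $v$ that is not incident to $I_0$. Since $I$ is good, one of the two edges at $v$ is $\varepsilon$. Let $f$ be the end of the other edge at $v$. The orbit $\varepsilon$ splits a vertex group $B$ of $T_I$ as $G_v*_{G_\varepsilon}B'$. If this amalgam is trivial, then $T_I$ dominates $T_{I\cup\{\varepsilon\}}$. Otherwise $G_v=G_f$, and $\varepsilon$ unfolds $f$. This proves (i).

Finitely many orbits unfolding $f$ split $B$ as a tree of groups, since none of them gives an HNN-extension. Let $x$ be the vertex to which $f$ is attached. For each edge, the side containing $x$ has fundamental group $C=G_x$. Suppose that two edges $\varepsilon,\varepsilon'$ do not lie on a common path starting at $x$. Then the far side of $\varepsilon'$ is contained in the near side of $\varepsilon$. So its group lies in $G_x$, and therefore equals $G_{\varepsilon'}$. This is impossible, as the amalgam defined by $\varepsilon'$ is non-trivial. Thus the tree is a line starting at $x$. Each interior vertex group lies in $G_x$, and so equals the preceding edge group. This proves (ii).
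\end{proof}

\begin{proof}[Proof of Corollary \ref{wall}]
If the linear group $G$ is not accessible, then Stallings' theorem, (F2) and (F4) give a sequence $T_n$ as above, with finite edge stabilizers, in which no $T_n$ dominates $T_{n+1}$. Finite subgroups are tame by Proposition \ref{linear}. Take $I$ as in Lemma \ref{unfold}. For each end that is unfolded, add to $I$ an orbit unfolding it whose edge group has least order. The resulting tree dominates every $T_{I\cup\{\varepsilon\}}$, and hence every $T_n$. It is refined by some $T_n$, which then dominates $T_{n+1}$, a contradiction.
\end{proof}

\subsection{Limits of unfoldings}

An infinite edge group may be unfolded infinitely often, and Theorem \ref{bound} does not prevent this. The next proposition shows that such a sequence has a limit, unless there is a splitting over subgroups of lower dimension.

\begin{prop}\label{limit}
Let $B$ be a group with a dimension function, generated by subgroups $P_1,\dots,P_s$ and finitely many elements, and let $C=P_1$ be tame. Suppose that $B_0=B$, $C_0=C$ and $B_{n-1}=C_{n-1}*_{C_n}B_n$ for all $n\geq1$. Suppose also that every $P_i$ is elliptic in the tree $R_n$ of the amalgam $B=C*_{C_n}B_n$, for all $n\geq1$. Then there is a $B$-tree $S$ in which every $P_i$ is elliptic, whose edge stabilizers are conjugate into $C$, and such that one of the following holds:
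\begin{enumerate}
\item[(i)] $S$ dominates every $R_n$;
\item[(ii)] $S$ is non-trivial and its edge stabilizers have dimension less than $r(C)$.
\end{enumerate}
\end{prop}

\begin{proof}
All closures are taken in $B$. Put $m=r(C)$. If the sequence $C_n$ is eventually constant, then (i) holds with $S=R_n$ for large $n$. So, after omitting some terms, we may assume that $[C:C_1]\geq3$. Then $C$ is closed by Lemma \ref{closedvertex}.

Let $L_n$ be the tree of the line of groups \eqref{eq:line}. It has the same elliptic subgroups as $R_n$, and it collapses onto $R_n$ and onto $L_{n-1}$. The vertices $bC$ of these trees will be called \emph{roots}. Distinct roots have distinct stabilizers. The \emph{cone} of the root $bC$ in $L_n$ is the union of the translates of the fundamental line by the elements of $bC$. Cones are subtrees, and each edge lies in exactly one of them. The stabilizer of an edge fixes the root of its cone. A cone in $L_n$ maps onto the corresponding cone in $L_{n-1}$, and onto the star of its root in $R_n$.

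A \emph{point} is an element $p=(p_n)$ of $\varprojlim V(L_n)$; in particular, roots are points. We say that $p$ lies in the cone of a root if every $p_n$ does. Each $P_i$ fixes a point $p^i$, which we take to be a root whenever possible. Indeed, if $P_i$ fixes no root, then it fixes no edge of $L_n$, and so it fixes a unique vertex of each $L_n$. Put $\Lambda=\bigcup_iBp^i$.

A pair of points $(p,q)$ is \emph{$\mu$-large} if $p=q$, or $p$ and $q$ lie in a common cone, or $r(B_p\cap B_q)>\mu$. In that case every pair of points lying between $p$ and $q$, in all the trees $L_n$, is also $\mu$-large. Let $\approx_\mu$ be the equivalence relation generated by the $\mu$-large pairs. Any two points are $\approx_{-1}$-equivalent.

\medskip\noindent\emph{Step 1. If $\Lambda$ lies in one $\approx_{m-1}$-class, then (i) holds.}

A subgroup of dimension at least $m$ fixes at most one root, so all the edges that it fixes lie in one cone. Hence the points of an $(m-1)$-large pair are at distance at most $2$ in each $R_n$. It follows that the distance in $R_n$ between two given points of $\Lambda$ is bounded independently of $n$.

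The inclusions $B_{n+1}\leq B_n$ and $C_{n+1}\leq C_n$ define morphisms $R_{n+1}\to R_n$ that send edges to edges and are the identity on roots. The graph $\varprojlim R_n$ has no circuits. The distance between two roots is non-decreasing in $n$, hence eventually constant, and from then on the geodesics between them map onto each other. So all roots lie in one component $S$ of $\varprojlim R_n$. This tree dominates every $R_n$, and its edge stabilizers fix roots. Each $P_i$ has bounded orbits in $S$, since the distance from $p^i$ to $p^1$ in $R_n$ is bounded.

\medskip
From now on we assume that $\Lambda$ lies in one $\approx_{\mu-1}$-class but not in one $\approx_\mu$-class, for some $\mu$ with $0\leq\mu<m$. We shall prove (ii). A \emph{scaffold} is a $B$-graph $Y$, together with an equivariant map $\phi$ from $V(Y)$ to the set of points and an invariant division of the edges into \emph{high} and \emph{low} ones, such that
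\begin{itemize}
\item the vertices of a high edge are sent to a $\mu$-large pair;
\item the stabilizer of a low edge is closed, has dimension $\mu$ and fixes a root;
\item each $P_i$ fixes a vertex $y_i$ with $\phi(y_i)=p^i$.
\end{itemize}
We denote by $Y^*$ the graph obtained by collapsing the high edges.

\medskip\noindent\emph{Step 2. Scaffolds exist.}

Join $p^1$ by chains of $(\mu-1)$-large pairs to each $p^i$, and to $bp^1$ for each of the finitely many additional generators $b$. The translates of these pairs are the edges of a $B$-graph whose vertices are points. Let $(p,q)$ be an edge that is not $\mu$-large. Then $p\neq q$, and $D=B_p\cap B_q$ has dimension $\mu$.

We claim that $\ov D$ fixes a point $p'$ such that $(p,p')$ is $\mu$-large. For large $n$, let $o_n$ be the root whose cone contains the first edge $e_n$ of $[p_n,q_n]$. Then $D$ fixes $o_n$, and so does $\ov D$, because $C$ is closed. If the sequence $o_n$ is eventually equal to a root $o$, then $p$ lies in the cone of $o$ and we take $p'=o$. Otherwise, for each large $n$ there is $l>n$ with $o_l\neq o_n$. The segment $[p_l,q_l]$ leaves the cone of $o_l$ at a vertex $x$ before it crosses $e_n$. This vertex lies on $[o_l,o_n]$, so it is fixed by $\ov D$, and its image in $L_n$ is $p_n$. Hence $\ov D$ fixes $p$, and we take $p'=p$.

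Choose $q'$ in the same way, and equivariantly replace $(p,q)$ by $(p,p')$, $(p',q')$ and $(q',q)$. The middle pair is either $\mu$-large or has stabilizer $\ov D$. Doing this for every orbit gives a scaffold.

\medskip\noindent\emph{Step 3. Let $\gamma$ be a closed path in a scaffold $Y$. There are a scaffold $Y'$ and, after subdivisions, a surjective morphism $\psi\colon Y^*\to Y'^*$ that is surjective on fundamental groups, kills $\gamma$, and preserves the stabilizer of each edge that it does not collapse.}

We use Dunwoody's tracks. Inserting backtracking, we may assume that $\gamma$ has length at least $3$. Attach a free orbit of discs to $Y$ along the translates of $\gamma$, and triangulate them equivariantly by diagonals. Call the resulting complex $K$. On each $1$-cell of $K$, from $y$ to $y'$ say, mark in order one point for each edge of the segment $[\phi(y)_n,\phi(y')_n]$ of $L_n$, and label it by that edge. Do this equivariantly, keeping the marks chosen for $n-1$. In each triangle join the marks with equal labels by disjoint arcs.

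The components of the union of the marks and arcs are the \emph{tracks}, and the components of its complement are the \emph{regions}. Every track meets $Y$, and every region is labelled by a vertex of $L_n$. Let $X_n$ be the $B$-graph with the regions as vertices and the tracks as edges. It is obtained from $X_{n+1}$ by collapsing the new tracks.

The regions that contain a vertex of $K$ or the central piece of a triangle form boundedly many orbits. Every other region is a band between two parallel tracks. Call a band \emph{twisted} if some element of $B$ interchanges its sides. Consider the orbits of core curves of twisted bands, together with the orbits of tracks outside a maximal subtree of $B\backslash X_n$. Counting intersections modulo $2$ assigns to each of them a function on the finite set of orbits of $1$-cells. These functions are linearly independent. Indeed, a vanishing sum would give a $B$-invariant two-colouring of $K$ whose colour changes exactly across the chosen cores and tracks. Invariance excludes the cores, and the maximal subtree then excludes the tracks. So the number of orbits of twisted bands and the first Betti number of $B\backslash X_n$ are bounded independently of $n$.

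The untwisted bands are just subdivision vertices of $X_n$. Let $X_n'$ be obtained by erasing them. By the previous paragraph, $X_n'$ has boundedly many orbits of edges. Since $X_n'$ is obtained from $X_{n+1}'$ by collapsing edges, the graphs $X_n'$ coincide for all large $n$. Call this graph $Y'$. The labels of the regions give an equivariant map from $V(Y')$ to the set of points, and the region containing $y_i$ is fixed by $P_i$ and is sent to $p^i$.

An edge $e'$ of $Y'$ is a family of parallel tracks. Declare it high if these tracks cross a high edge of $Y$, or if $r(B_{e'})>\mu$. In both cases its vertices are sent to a $\mu$-large pair; in the first case this is because they lie between the points of such a pair. Otherwise the tracks cross a low edge $e$, and $B_e\leq B_{e'}$. Since $B_e$ is closed, $B_{e'}=B_e$, and we declare $e'$ low. Thus $Y'$ is a scaffold.

For large $n$, the natural map $Y\to X_n$ is surjective and extends to $K$, so it kills $\gamma$. It is surjective on fundamental groups, because the regions are connected and $\pi_1(Y)$ maps onto $\pi_1(K)$. It induces the required morphism $\psi$.

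\medskip\noindent\emph{Step 4. Conclusion.}

The values of $\chi$ are discrete and bounded below, so there is a scaffold $Y$ with $\chi(Y^*)$ minimal. Apply Step 3 to a closed path $\gamma$ in $Y$. Two distinct edges at a vertex that $\psi$ sends to the same oriented edge have the stabilizer of that edge, and therefore lie in different orbits. Hence $\psi$ is a finite sequence of collapses and folds, followed by a locally injective morphism, and each fold is a slide followed by a collapse. The last morphism is surjective and is surjective on fundamental groups, so it is an isomorphism \cite{St83}.

By Lemma \ref{collapse} and the choice of $Y$, none of these collapses changes $\chi$. The edge stabilizers are closed. So each collapsed edge has its vertices in different orbits and has the same stabilizer as one of them. Such a collapse contracts disjoint stars, and is a homotopy equivalence. Hence $\psi$ is a homotopy equivalence, and $\gamma$ is already null-homotopic in $Y^*$. As $\gamma$ was arbitrary, $S=Y^*$ is a tree.

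It remains to see that $S$ is non-trivial. Suppose that $B$ fixes a vertex $z$. Since $m>\mu$, the group $C$ fixes no edge of $S$, so $z$ is the image of $y_1$ and of all its translates. Thus all roots are $\approx_\mu$-equivalent. If $p^i$ is not a root, then $P_i$ fixes no root and hence no edge of $S$, so $y_i$ also maps to $z$. Therefore $\Lambda$ lies in one $\approx_\mu$-class, a contradiction.
\end{proof}

\subsection{The JSJ-decomposition}

\begin{thm}\label{jsj}
Let $G$ be a finitely generated group with a dimension function of height $h$. Let $\A$ be a family of tame subgroups, closed under conjugation and under taking subgroups. Then $G$ has a JSJ-decomposition over $\A$.
\end{thm}

\begin{proof}
Let $\U_m$ be the family of universally elliptic members of $\A$ of dimension at most $m$. It is closed under conjugation and under taking subgroups. By (F3), given two $\U_m$-trees, there is a $\U_m$-tree that refines the first and dominates the second. We construct, by induction on $m$, a minimal $\U_m$-tree $J_m$ that dominates all $\U_m$-trees. The tree $J_{-1}$ is a vertex, and $J_h$ will be the JSJ-decomposition.

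Since $G$ is countable, there is a sequence of minimal $\U_m$-trees $J_{m-1}=T_0,T_1,\dots$, each refining the previous one, such that an element that is elliptic in all $T_n$ is elliptic in all $\U_m$-trees. Take $I$ as in Lemma \ref{unfold}. Let $f$ be an end of an edge of $G\backslash T_I$, with edge group $C$ and vertex group $B$. We claim that a single $\U_m$-tree dominates $T_{I\cup\{\varepsilon\}}$ for all $\varepsilon$ unfolding $f$.

This is clear if there is no such $\varepsilon$, or if there is a last one. Otherwise choose a cofinal increasing sequence of them. By (F4), Proposition \ref{limit} applies to $B$, with the incident edge groups as $P_1,\dots,P_s$. Refine $T_I$ by the tree $S$ that it provides. In case (i) this proves the claim. In case (ii), collapsing the edges of $T_I$ gives a $\U_{m-1}$-tree in which $B$ is not elliptic. This is impossible, because $B$ is elliptic in $J_{m-1}$.

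There are only finitely many ends $f$. So some minimal $\U_m$-tree $J_m$ dominates $T_I$ and all the trees $T_{I\cup\{\varepsilon\}}$, and hence all $T_n$. Let $H$ be a vertex group of $J_m$ and let $T$ be any $\U_m$-tree. Every element of $H$ is elliptic in $T$, and by (F4) the group $H$ is generated by finitely many subgroups that are elliptic in $T$. The fixed subtrees of these subgroups meet pairwise, since otherwise $H$ would contain a hyperbolic element. So they have a common vertex, and $H$ is elliptic in $T$. Thus $J_m$ dominates $T$.
\end{proof}

Theorem \ref{mainjsj} follows from Theorem \ref{jsj} and Proposition \ref{linear}.

\section{Examples}

Two known families of splittings show that Theorem \ref{main} needs both the dependence on $n$ and the restriction on the edge groups.

\begin{example}
Let $G_k=\langle a_0,\dots,a_k\mid a_i^2=a_{i+1}^3,\ 0\leq i<k\rangle$; see \cite{Lev} for the number of generators of such groups in general. The presentation describes a minimal reduced line of infinite cyclic groups with $k$ edges. We have $a_i^{3^i}\in\langle a_0\rangle$ and $a_i^{2^{k-i}}\in\langle a_k\rangle$, so $G_k=\langle a_0,a_k\rangle$.

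The element $z=a_0^{2^k}$ is a power of every $a_i$. Hence it is central, and $G_k/\langle z\rangle$ is the fundamental group of a line of finite groups, which is virtually free. It follows that $G_k$ is virtually the direct product of $\Z$ and a free group of finite rank, so it is linear over $\Z$. Thus there is no bound in terms of $d(G)$ alone.
\end{example}

\begin{example}
Let $F\leq\GL_2(\Z)$ be free on $a,b$. For every $k$, the group $F$ is the fundamental group of the minimal reduced line with vertex groups $\langle a^{2^i},b^{2^{k-i}}\rangle$, $0\leq i\leq k$, and edge groups $\langle a^{2^{i+1}},b^{2^{k-i}}\rangle$, $0\leq i<k$ (cf.\ \cite{BF1}). Proposition \ref{count} still holds for these splittings. It is Lemma \ref{line} that fails, because the edge groups are not small.
\end{example}

\end{document}
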